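\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GD}{\mathcal{G}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{The triangular lattice maximizes the growth rate\\ of planar spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}
\begin{abstract}
Large pieces of the triangular lattice with $n$ vertices have
$(5.0295\ldots)^{n+o(n)}$ spanning trees. We prove that no simple planar graph
with $n$ vertices has more than $(5.0295\ldots)^n$, and that each vertex of
degree other than six costs a constant factor. This determines the growth rate
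studied by Rib\'o Mor and Rote \cite{Ribo,Rote}, for which the previous upper
bound was $5.2852$ \cite{BS}. The result comes from a more general one: Kenyon's
local formula for the determinant of the isoradial Laplacian is an upper bound
for every planar graph and every choice of weights.
\end{abstract}

\section{Introduction}\label{sec0}

\noindent In this paper, we find the exponential growth rate of the largest
number of spanning trees that a simple planar graph with $n$ vertices can have.
Our starting point is the method of Kenyon \cite{Kenyon} and de Tili\`ere
\cite{dT} for isoradial graphs. One differentiates the logarithm of the partition
function with respect to the edge parameters, recognizes the derivative of a sum
of local terms, and finds the constant of integration at a degenerate weight
function. We carry out these three steps on an arbitrary finite planar graph. The
local terms are then no longer explicit, but each of them turns out to be at most
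its isoradial value. We first give the setting and the earlier bounds.

\subsection{Spanning trees}\label{subsec01}

\noindent Let $G$ be a finite connected graph embedded in the sphere, with $n$
vertices and $m$ edges. Loops and multiple edges are allowed, unless $G$ is said
to be simple. Suppose that each edge $e$ has a weight $c_e>0$. The
{\bf partition function} of spanning trees is
\[
Z(G,c)=\sum_{T}\prod_{e\in T}c_e,
\]
where the sum is over the spanning trees of $G$. We write $\tau(G)=Z(G,1)$ for
their number, and $t_n$ for the maximum of $\tau(G)$ over simple planar graphs
with $n$ vertices. The problem is to compute
\begin{equation}\label{equ1}
C=\lim_{n\rightarrow\infty}t_n^{1/n}.
\end{equation}

\subsection{Earlier bounds}\label{subsec02}

\noindent The constant $C$ was studied by Rib\'o Mor and Rote \cite{Ribo,Rote}.
One motivation is that numbers of spanning trees control the size of the integer
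grid needed to realize a convex $3$-polytope \cite{RRS}. The triangular lattice,
whose growth rate was computed by Wu \cite{Wu}, gives $C\geq 5.0295\ldots$. In the
other direction, the dual of a triangulation is cubic, and McKay's bound for
regular graphs \cite{McKay} gives $C\leq 16/3$. The best upper bound we know of is
$C\leq 5.2852$, obtained by Buchin and Schulz \cite{BS} from a linear program.
For $3$-connected planar graphs with no triangular face, respectively with no
triangular or quadrilateral face, they obtain the constants $3.4162$ and $2.7156$.

\subsection{The isoradial formula}\label{subsec03}

\noindent Let $L(x)=-\int_0^x\log(2\sin t)\,dt$ be Lobachevsky's function. For
$a\in[0,1]$ and $c>0$, set
\[
s(a)=\frac{2}{\pi}\left(L\Big(\frac{\pi a}{2}\Big)+L\Big(\frac{\pi(1-a)}{2}\Big)\right),
\qquad
\vphi(c)=\max_{0\leq a\leq 1}\big(s(a)+a\log c\big).
\]
We have $s(0)=s(1)=0$, $s'(a)=-\log\tan(\pi a/2)$ and $s''\leq-\pi$. Hence, if
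$c=\tan\theta$ with $0<\theta<\pi/2$, the maximum is attained at $a=2\theta/\pi$,
and
\begin{equation}\label{equ2}
\vphi(\tan\theta)=\frac{2}{\pi}\left(\theta\log\tan\theta+L(\theta)
+L\Big(\frac{\pi}{2}-\theta\Big)\right).
\end{equation}

Attach to each edge $e$ of a planar graph a unit rhombus having $e$ as a diagonal,
with angle $2\theta_e$ at the ends of $e$, where $c_e=\tan\theta_e$. The weighted
graph is {\bf isoradial} when these rhombi tile the plane. Kenyon \cite{Kenyon}
proved that for a periodic isoradial graph, the logarithm of the determinant of the
Laplacian per fundamental domain is the sum of the $\vphi(c_e)$ over the edges of
that domain. De Tili\`ere \cite{dT} proved that his companion formula for the Dirac
operator is the growth rate of the toroidal dimer partition function. For the
triangular lattice all angles $\theta_e$ are $\pi/6$, and the logarithmic growth
rate of the number of spanning trees per vertex is
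\[
h=3\,s\Big(\frac13\Big)=\frac{15}{\pi}L\Big(\frac{\pi}{3}\Big)=1.6153\ldots,
\qquad e^h=5.0295\ldots
\]

\subsection{Results}\label{subsec04}

\noindent Define the {\bf defect} of $G$ to be $\df(G)=\sum_v|\deg v-6|$, where
the sum is over the vertices of $G$.

\begin{thm}\label{thm1}
There is a constant $\kappa>0$ such that every simple planar graph $G$ with
$n\geq 3$ vertices satisfies
\[
\tau(G)\leq\exp\big(hn-\kappa\df(G)\big).
\]
The limit \eqref{equ1} exists, and $C=e^h=5.0295\ldots$
\end{thm}

\begin{thm}\label{thm2}
For every finite connected planar graph $G$, and all weights $c_e=\tan\theta_e$
with $0<\theta_e<\pi/2$,
\begin{equation}\label{equ3}
\log Z(G,c)\leq\frac{2}{\pi}\sum_{e}\left(\theta_e\log\tan\theta_e+L(\theta_e)
+L\Big(\frac{\pi}{2}-\theta_e\Big)\right).
\end{equation}
\end{thm}

\begin{itemize}
\item Theorem \ref{thm1} also constrains the graphs which nearly attain the
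maximum. If $\tau(G)=e^{hn-o(n)}$, then all but $o(n)$ vertices of $G$ have
degree six.
\item Theorem \ref{thm2} assumes nothing about the sums of the angles around
vertices or faces, so the rhombi may form a sphere with arbitrary conical
singularities. Its right hand side depends on the list of weights only, and not on
the graph.
\end{itemize}

\subsection{Example: graphs without small faces}\label{subsec05}

\noindent Suppose that all faces of $G$ have degree at least $k\geq3$, and let
$a=(k-2)/k$. Euler's formula gives $m\leq(n-1)/a$. Apply Theorem \ref{thm2} with
the constant weight $c=\tan(\pi a/2)$. Since $Z(G,c)=c^{n-1}\tau(G)$ and
$\vphi(c)>0$,
\[
\log\tau(G)\leq m\,\vphi(c)-(n-1)\log c\leq(n-1)\frac{s(a)}{a}.
\]
The resulting constants are as follows.
\[
\begin{array}{c|cccc}
k&3&4&5&6\\ \hline
e^{s(a)/a}&5.029\ldots&3.209\ldots&2.574\ldots&2.242\ldots\\
\text{bound of \cite{BS}}&5.2852&3.4162&2.7156&
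\end{array}
\]
For $k=3,4,6$, they are the growth rates of the triangular, square and hexagonal
lattices, and so cannot be improved. We do not claim this for $k=5$.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec1}

\noindent In Section \ref{subsec11}, we pass from spanning trees to dimers. From
the zeros of the generating functions of the height, we build a family of perfect
matchings indexed by $u\in[0,1]$. It attaches a step function $\sigma_e$ to each
edge $e$ of $G$, and this function plays the role of the rhombus angle. In Section
\ref{subsec12}, we follow the scheme of \cite{Kenyon,dT} to write $\log Z$ exactly
as a sum of terms, each depending on one $\sigma_e$. Section \ref{subsec13} gives a
sharp bound for such a term. The two theorems are deduced in Section
\ref{subsec14}.

Until then, we assume that $G$ has at least two edges, no loop and no cut vertex.
The dual graph then has the same properties.

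\subsection{Dimers on the double graph}\label{subsec11}

\subsubsection{Definition}\label{subsec111}

\noindent Put a black vertex at each vertex and in each face of $G$, and a white
vertex on each edge. Join the white vertex $e$ to the two ends of $e$ and to the
two faces along $e$. This gives a quadrangulation of the sphere. Choose a vertex
$r$ of $G$ and a face $r^*$ containing it, and delete these two black vertices
with their edges. What remains is the {\bf double graph} $\GD$. The quadrilaterals
touching $r$ or $r^*$ merge into the {\bf outer face} $o$. The others are the
{\bf inner faces}.

Given positive weights $\nu_\eps$ on the edges $\eps$ of $\GD$, let $\nu(M)$ be the
product of the weights in a perfect matching $M$, and set
\[
Z(\nu)=\sum_M\nu(M),\qquad
\rho_\eps=\frac{\partial\log Z(\nu)}{\partial\log\nu_\eps}.
\]
Thus $\rho_\eps$ is the probability of the edge $\eps$. By the generalized
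Temperley bijection \cite{KPW}, spanning trees of $G$ correspond to perfect
matchings of $\GD$. Each vertex is matched to the first edge of its path to $r$ in
the tree, and each face to the first edge of its path to $r^*$ in the dual tree.
Consequently,
\begin{equation}\label{equ4}
Z(\nu)=Z(G,c)\quad\text{when}\quad
\nu_\eps=\begin{cases}c_e&\text{if $\eps$ joins $e$ to a vertex of $G$,}\\
1&\text{if $\eps$ joins $e$ to a face of $G$.}\end{cases}
\end{equation}
In Sections \ref{subsec11} and \ref{subsec12}, the weights $\nu$ are arbitrary.

We record some properties of $\GD$. It is connected, because $G-r$ is, and its
vertices have degree at least two. Each edge lies in some perfect matching. Indeed,
for the edge joining $e$ to a vertex $v\neq r$, add $e$ to a spanning tree of
$G-v$, and argue dually for faces. It follows that each edge is also avoided by some
perfect matching. Finally, $Z(\nu)$ is an irreducible polynomial. To see this, note
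that it is homogeneous of degree one in the variables at any given vertex. In a
factorization these variables all occur in the same factor, and $\GD$ is connected.

For an edge $\eps$, let $x_\eps^-$ and $x_\eps^+$ be the faces just before and just
after $\eps$, counterclockwise around its white end. Fix a perfect matching $M_0$.
The {\bf height function} of a perfect matching $M$ is defined on faces by
\[
H_M(o)=0,\qquad H_M(x_\eps^+)-H_M(x_\eps^-)=\II_M(\eps)-\II_{M_0}(\eps).
\]
The {\bf twisted partition function} of a face $x$ is the Laurent polynomial
\[
Y_x(z)=\sum_M\nu(M)\,z^{H_M(x)}.
\]

Choose a dual path from $o$ to $x$. Let $\gamma(\eps)$ be the number of times it
crosses $\eps$ from $x_\eps^-$ to $x_\eps^+$, minus the number of opposite crossings.
Then $H_M(x)=\gamma(M)-\gamma(M_0)$, where $\gamma(M)=\sum_{\eps\in M}\gamma(\eps)$.
By Kasteleyn's theorem \cite{Kasteleyn}, there are signs $\sgn(\eps)$ whose product
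around each face of degree $2k$ is $(-1)^{k+1}$, and with these signs all perfect
matchings have the same sign in the determinant. So if $K_z$ is the white-by-black
matrix to which each edge $\eps$ contributes $\sgn(\eps)\nu_\eps z^{\gamma(\eps)}$,
then
\begin{equation}\label{equ5}
\det K_z=\pm z^{\gamma(M_0)}\,Y_x(z).
\end{equation}

\subsubsection{Zeros of the twisted partition functions}\label{subsec112}

\noindent The definition of $Y_x$ and equation \eqref{equ5} make sense on any finite
connected bipartite graph in the sphere which has a perfect matching, possibly with
multiple edges. The next lemma holds in this generality. Reality of zeros of this
kind is familiar from the Harnack property of dimer spectral curves \cite{KOS}. We
give a direct proof.

\begin{lem}\label{lem3}
The function $Y_x$ has no zero in $\CC\setminus(-\infty,0]$.
\end{lem}

\begin{proof}
Let $z\neq0$ be a zero, and let $F\neq0$ be a function on black vertices with
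$K_zF=0$. Consider the graph formed by the black vertices where $F\neq0$, all their
edges and all their neighbors. Let $\Gamma$ be one of its components, with $B$ black
vertices, $W$ white vertices, $E$ edges and $\Phi$ faces.

For an edge $\eps$ of $\Gamma$ with black end $b$, put
$t_\eps=\sgn(\eps)\nu_\eps z^{\gamma(\eps)}F(b)\neq0$. A {\em corner} is a pair
$(\eps,\eps')$ of edges of $\Gamma$ such that $\eps'$ follows $\eps$
counterclockwise around a white vertex. To a corner we attach the number
$\delta=|\arg(-t_{\eps'}/t_\eps)|\in[0,\pi]$. Thus $\pi-\delta$ is the angle between
$t_\eps$ and $t_{\eps'}$.

At a white vertex the $t_\eps$ sum to zero, so their directions do not lie in an
open half-circle. A closed path on the unit circle through these directions
therefore has length at least $2\pi$. Hence the $\delta$'s at a white vertex of
degree $d$ add up to at most $\pi(d-2)$. By Euler's formula,
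\begin{equation}\label{equ6}
\sum\delta\leq\pi(E-2W)=\pi\big(\Phi-(W-B)\big)-2\pi.
\end{equation}

Now let $X$ be a face of $\Gamma$, with boundary walk of length $2k$. Suppose that
its interior contains $\ell$ vertices, $E'$ edges and $\Phi'$ faces of the original
graph, so that $\ell-E'+\Phi'=1$. Multiplying the sign conditions of these faces
shows that the product of the signs along the boundary of $X$ is
$(-1)^{k+E'+\Phi'}=(-1)^{k+1+\ell}$. In the product of $-t_{\eps'}/t_\eps$ over the
$k$ corners of $X$, the values of $F$ cancel. This product is thus a positive
multiple of $(-1)^{\ell+1}z^j$, where $j=\II_{o\subset X}-\II_{x\subset X}$. If
$\ell$ is even, the $\delta$'s of $X$ therefore add up to at least
$\pi-|j|\,|\arg z|$.

If $\ell$ is odd, then $M_0$ matches some vertex inside $X$ to a vertex of $\Gamma$.
The latter is white, since $\Gamma$ contains all neighbors of its black vertices.
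Exactly $W-B$ white vertices of $\Gamma$ are matched outside $\Gamma$, so at most
$W-B$ faces have $\ell$ odd. The sum of $|j|$ over all faces is at most $2$, so
\[
\sum\delta\geq\pi\big(\Phi-(W-B)\big)-2|\arg z|.
\]
Comparing with \eqref{equ6} gives $|\arg z|=\pi$.
\end{proof}

We return to $\GD$, and change variables by $z=1-1/\zeta$. This map preserves the
upper half-plane and sends $(0,1)$ onto $(-\infty,0)$. By Lemma \ref{lem3},
\[
Y_x(z)=Z(\nu)\,z^{m_x}\prod_k\Big(1-\frac{u_{x,k}}{\zeta}\Big),
\]
for an integer $m_x$ and numbers $u_{x,k}\in(0,1)$, which we call the {\bf roots} of
$x$. The outer face has none. For $u\in(0,1)$, set
\[
N_x(u)=m_x+\#\{k:u_{x,k}>u\},\qquad
\chi_\eps(u)=N_{x_\eps^+}(u)-N_{x_\eps^-}(u)+\II_{M_0}(\eps),
\]
and define $R_\eps(z)=z^{\II_{M_0}(\eps)}Y_{x_\eps^+}(z)/Y_{x_\eps^-}(z)$. Since
$\log(1-v/\zeta)=\int_0^v\frac{du}{u-\zeta}$ for $0\leq v\leq1$, we have
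\begin{equation}\label{equ7}
\log z=\int_0^1\frac{du}{u-\zeta},\qquad
\log R_\eps(z)=\int_0^1\frac{\chi_\eps(u)}{u-\zeta}\,du .
\end{equation}
Here the logarithms are analytic for $z\notin(-\infty,0]$, and real for $z>0$.

\begin{lem}\label{lem4}
For every $u\in(0,1)$ which is not a root, $\eps\mapsto\chi_\eps(u)$ is the indicator
function of a perfect matching of $\GD$. Moreover, $\int_0^1\chi_\eps=\rho_\eps$.
\end{lem}

\begin{proof}
Write $Y_{x_\eps^-}=P+Q$, where $P$ is the contribution of the matchings containing
$\eps$. Then $R_\eps=(Q+zP)/(Q+P)$. As $\zeta\to\infty$, this is
$1-\rho_\eps/\zeta+O(\zeta^{-2})$, and \eqref{equ7} gives the second statement.

The $\chi_\eps(u)$ are integers, and by telescoping they sum to $1$ at each vertex.
It remains to prove that they are nonnegative. Replace $\eps$ by two parallel edges
of weights $\beta\nu_\eps$ and $\alpha\nu_\eps$, and apply Lemma \ref{lem3} to the
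face between them. We obtain
\begin{equation}\label{equ8}
Q(z)+(\alpha+\beta z)P(z)\neq0\qquad\text{for }\alpha,\beta>0,\ z\notin(-\infty,0].
\end{equation}
The same holds for $(\alpha,\beta)=(1,0)$ and $(0,1)$, by Lemma \ref{lem3} for $\GD$.
Hence
\[
\log R_\eps(z)=\int_{[1,z]}\frac{P(z)\,dw}{Q(z)+wP(z)},
\]
since both sides are analytic in $z$ and agree for $z>0$. The imaginary part is the
signed angle under which the segment from $1$ to $z$ is seen from the point
$w(z)=-Q(z)/P(z)$, and it is zero if $P(z)=0$. It lies in $(-\pi,\pi)$.

Let $z$ tend to $z_0=1-1/u$ from the upper half-plane. By \eqref{equ7}, the angle
tends to $\pi\chi_\eps(u)$. Suppose that the limit is $-\pi$. Then $R_\eps(z_0)<0$,
so $w(z)$ tends to a point of the open interval $(z_0,1)$. As the angle is negative,
$w(z)$ lies vertically above an interior point of the segment for $z$ close to $z_0$.
It is then of the form $\alpha+\beta z$ with $\alpha,\beta>0$, which contradicts
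\eqref{equ8}.
\end{proof}

\subsection{Local formula for the partition function}\label{subsec12}

\noindent Let $e$ be an edge of $G$. Label the four edges of the quadrangulation at
the white vertex $e$ counterclockwise as $\eps_0,\ldots,\eps_3$, so that $\eps_0$ and
$\eps_2$ lead to vertices of $G$. Set $\chi_\eps=0$ and $\rho_\eps=0$ for deleted
edges, and extend all $\chi_\eps$ by zero outside $(0,1)$. Define
\[
\sigma_e=\chi_{\eps_0}+i\chi_{\eps_1}-\chi_{\eps_2}-i\chi_{\eps_3}.
\]
By Lemma \ref{lem4}, this is a step function with values in $\{\pm1,\pm i\}$ on
$(0,1)$. For $\sigma=f+ig\in L^2(\RR)$, with $f$ and $g$ real, let
\[
S(\sigma)=\frac12\int_\RR f(u)\left(\mathrm{p.v.}\!\int_\RR\frac{g(u')}{u'-u}\,du'\right)du .
\]
The Hilbert transform is bounded and antisymmetric on $L^2(\RR)$. Hence $S$ is
continuous, and $S(i\sigma)=S(\sigma)$.

\begin{prop}\label{prop5}
For all positive weights $\nu$,
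\begin{equation}\label{equ9}
\log Z(\nu)=\sum_{\eps}\rho_\eps\log\nu_\eps+\sum_eS(\sigma_e),
\end{equation}
where $\eps$ runs over the edges of $\GD$, and $e$ over those of $G$.
\end{prop}

\begin{proof}
Denote the right hand side by $\Psi(\nu)$. The roots depend continuously on $\nu$,
because the extreme coefficients of each $Y_x$ are positive. So $\Psi$ is continuous.

\medskip\noindent{\em Generic weights.}
Each $Y_x$ is, up to a power of $z$, the image of $Z(\nu)$ under the automorphism
$\nu_\eps\mapsto\nu_\eps z^{\gamma(\eps)}$ of the ring of Laurent polynomials in $z$
and $\nu$. It is therefore irreducible in this ring. The quotient
$Y_{x_\eps^+}/Y_{x_\eps^-}$ is not a monomial, since $\eps$ lies in some perfect
matchings and not in others. So these two polynomials are coprime. Taking resultants,
we find a nonzero polynomial in $\nu$, off whose zero set no two adjacent faces have
a common root. Call such weights {\em generic}.

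Assume that $\nu$ is generic, and let $u$ be a root of an inner face $x$. Let $e$ be
one of the two white vertices of $x$, and suppose that $x$ lies between
$\eps=\eps_j$ and $\eps'=\eps_{j+1}$, with indices modulo $4$. At $u$, the function
$\chi_\eps$ decreases by the multiplicity of $u$, and $\chi_{\eps'}$ increases by the
same amount. So $u$ is a simple root, it depends smoothly on $\nu$, and $\sigma_e$
jumps from $i^j$ to $i^{j+1}$ at $u$. Every jump of $\sigma_e$ inside $(0,1)$ arises
in this way from exactly one face.

\medskip\noindent{\em Derivative with respect to a root.}
Using $\rho_\eps=\int\chi_\eps$, view $\Psi$ as a function of the weights and of the
roots, taken as independent variables. We claim that at the actual roots,
\begin{equation}\label{equ10}
\frac{\partial\Psi}{\partial u}=0 .
\end{equation}

We first differentiate $S(\sigma_e)$, and may assume that $j=0$. Write
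$\sigma_e=f+ig$, and let $(\alpha,u)$ and $(u,\beta)$ be the two steps meeting at $u$.
Their mutual contribution to $S(\sigma_e)$ is
\[
\tfrac12\big[(\beta-\alpha)\log(\beta-\alpha)-(u-\alpha)\log(u-\alpha)
-(\beta-u)\log(\beta-u)\big],
\]
whose derivative in $u$ is $\frac12\,\mathrm{p.v.}\!\int_\alpha^\beta\frac{du'}{u'-u}$.
The remaining contributions have derivative $\frac12\int\frac{(f+g)(u')}{u'-u}\,du'$,
the integral being over the complement of $(\alpha,\beta)$. On $(0,1)$ we have
$f+g=2(\chi_\eps+\chi_{\eps'})-1$, which equals $1$ on $(\alpha,\beta)$. So by
\eqref{equ7}, with $z=1-1/u$,
\[
\frac{\partial S(\sigma_e)}{\partial u}
=\frac12\,\mathrm{p.v.}\!\int_0^1\frac{(f+g)(u')}{u'-u}\,du'
=\log\big|(R_\eps R_{\eps'})(z)\big|-\frac12\log|z|.
\]
The factor $Y_x$ cancels in $R_\eps R_{\eps'}$, so this product is finite and nonzero
at $z$.

Let $P_\eps$ be the contribution to $Y_x(z)$ of the matchings containing $\eps$.
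Since $Y_x(z)=0$ and $x=x_\eps^+=x_{\eps'}^-$,
\[
z^{-\II_{M_0}(\eps)}Y_{x_\eps^-}(z)=(z^{-1}-1)P_\eps,\qquad
z^{\II_{M_0}(\eps')}Y_{x_{\eps'}^+}(z)=(z-1)P_{\eps'}.
\]
Thus $P_\eps$ and $P_{\eps'}$ are nonzero, and
$(R_\eps R_{\eps'})(z)=-zP_{\eps'}/P_\eps$. Let $\bar\eps,\bar\eps'$ be the
corresponding edges at the other white vertex of $x$. The derivative of $\rho$ with
respect to $u$ is $1$ on $\eps,\bar\eps$, it is $-1$ on $\eps',\bar\eps'$, and it is
$0$ elsewhere. Therefore
\begin{equation}\label{equ11}
\frac{\partial\Psi}{\partial u}
=\log\left|z\;\frac{\nu_\eps\nu_{\bar\eps}}{\nu_{\eps'}\nu_{\bar\eps'}}\;
\frac{P_{\eps'}P_{\bar\eps'}}{P_\eps P_{\bar\eps}}\right| .
\end{equation}

By \eqref{equ5}, each $P$ is, up to a common factor, an entry of $K_z$ times its
cofactor. The matrix of cofactors has rank at most one, because $\det K_z=0$. The
pairs $\{\eps,\bar\eps\}$ and $\{\eps',\bar\eps'\}$ are the two pairs of opposite
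sides of $x$, so they cover the same four vertices, and the cofactors cancel in
\eqref{equ11}. The weights cancel as well. What remains is
\[
\big(1+\gamma(\eps')+\gamma(\bar\eps')-\gamma(\eps)-\gamma(\bar\eps)\big)\log|z| .
\]
This is zero, because the dual path enters $x$ once more than it leaves it. We have
proved \eqref{equ10}.

\medskip\noindent{\em Constant of integration.}
By \eqref{equ10}, at generic weights
\[
d\Psi=\sum_\eps\rho_\eps\,d\log\nu_\eps=d\log Z .
\]
A segment starting at a generic point contains finitely many non-generic points. So
the continuous function $\Psi-\log Z$ is constant. Now give weight $1$ to the edges
of $M_0$ and weight $t$ to the others, and let $t\to0$. Then $Z\to1$, and
$\rho_\eps=O(t)$ for $\eps\notin M_0$. Hence the first sum in \eqref{equ9} tends to
$0$. Each $\sigma_e$ tends in $L^2$ to a function $i^j\II_{[0,1]}$, on which $S$
vanishes. So the constant is $0$.
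\end{proof}

\subsection{Bound on the local term}\label{subsec13}

\noindent Fix $c>0$, and let $\Diamond=\{p+iq:|p|+|q|\leq1\}$. For $p+iq\in\Diamond$
and $|p|\leq a\leq1-|q|$, consider the four angles
\[
\theta_0=\tfrac\pi2(a+p),\quad\theta_1=\tfrac\pi2(1-a+q),\quad
\theta_2=\tfrac\pi2(a-p),\quad\theta_3=\tfrac\pi2(1-a-q),
\]
whose sum is $\pi$. Define
\[
\Lambda(p,q,a)=\frac1\pi\sum_{j=0}^3L(\theta_j)+a\log c,\qquad
V(p+iq)=\max_a\Lambda(p,q,a).
\]
This is a weighted version of the local entropy of domino tilings found by Cohn,
Kenyon and Propp \cite{CKP}. It is continuous on $\Diamond$, and even in $p$ and in
$q$. As $L(0)=L(\pi)=0$,
\begin{equation}\label{equ12}
V(0)=\vphi(c),\qquad V(\pm1)=\log c,\qquad V(\pm i)=0 .
\end{equation}
The next lemma is a case of the Monge--Amp\`ere equation of \cite{KOS}. We include
the computation in order to fix the constant.

\begin{lem}\label{lem6}
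In the interior of $\Diamond$, the function $V$ is smooth, and its Hessian $V''$ is
negative definite with determinant $\pi^2/4$.
\end{lem}

\begin{proof}
Let $C_j=\cot\theta_j$, and let $e_1,e_3$ be the elementary symmetric functions of
$C_0,\ldots,C_3$ of degree $1$ and $3$. The Hessian of $\Lambda$ in $(p,q,a)$ is
\[
-\frac\pi4\begin{pmatrix}
C_0+C_2&0&C_0-C_2\\ 0&C_1+C_3&C_3-C_1\\ C_0-C_2&C_3-C_1&e_1
\end{pmatrix}.
\]
Without the prefactor, its determinant is
$4C_1C_3(C_0+C_2)+4C_0C_2(C_1+C_3)=4e_3$. The product
$\prod_j(C_j+i)=-1/\prod_j\sin\theta_j$ is real, so $e_3=e_1$. Moreover
$C_0+C_2=\sin(\pi a)/(\sin\theta_0\sin\theta_2)>0$, and similarly $C_1+C_3>0$. So the
Hessian of $\Lambda$ is negative definite.

The derivative
$\partial_a\Lambda=\log c-\frac12\log\frac{\sin\theta_0\sin\theta_2}{\sin\theta_1\sin\theta_3}$
goes from $+\infty$ to $-\infty$ as $a$ goes from $|p|$ to $1-|q|$. The maximizer is
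thus interior, and it is smooth in $(p,q)$. Then $V''$ is the Schur complement of the
last diagonal entry. It is negative definite, with determinant
$(\pi/4)^2\cdot4e_3/e_1=\pi^2/4$.
\end{proof}

We now use a superharmonic function, as in the classical sharp inequalities for
conjugate functions \cite{Pichorides}.

\begin{prop}\label{prop7}
If $\sigma:\RR\to\Diamond$ is measurable and compactly supported, then
\[
S(\sigma)\leq\int_\RR\big(V(0)-V(\sigma(u))\big)\,du .
\]
\end{prop}

\begin{proof}
Extend $\sigma=f+ig$ to the upper half-plane $\{\zeta=u+iy:y>0\}$ by the Poisson
integral. The extension takes values in the interior of $\Diamond$. The holomorphic
function $\int\frac{g(u')}{u'-\zeta}\,du'$ has imaginary part $\pi g$. Call its real
part $k$, and set
\[
U=V(\sigma)-V(0)+\tfrac12fk,\qquad
J=\partial_uf\,\partial_yg-\partial_yf\,\partial_ug .
\]
By the Cauchy--Riemann equations, $\Delta(fk)=2\nabla f\cdot\nabla k=2\pi J$. Let
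$D\sigma$ be the Jacobian matrix of $(f,g)$, and let $B=(-V''(\sigma))^{1/2}D\sigma$.
Since $f$ and $g$ are harmonic, Lemma \ref{lem6} gives
\[
\Delta\big(V(\sigma)\big)=-\operatorname{tr}(B^tB)\leq-2|\det B|=-\pi|J| .
\]
Hence $\Delta U\leq0$.

At infinity, $f,g,k$ are $O(|\zeta|^{-1})$ and their gradients are $O(|\zeta|^{-2})$.
Since $\nabla V(0)=0$, we get $U=O(|\zeta|^{-2})$ and $\nabla U=O(|\zeta|^{-3})$. For
$\eta>0$, Green's formula then yields
\[
\int_\RR U(u+i\eta)\,du=\iint_{y>\eta}(y-\eta)\,\Delta U\,du\,dy\leq0 .
\]
Let $\eta\to0$. The functions $f$ and $k$ converge in $L^2(\RR)$ to their boundary
values, so $\frac12\int fk\to S(\sigma)$. The integral of $V(\sigma)-V(0)$ converges by
dominated convergence.
\end{proof}

\subsection{Proof}\label{subsec14}

\noindent{\bf Proof of Theorem \ref{thm2}.}
The partition function is a product over the blocks of $G$. A loop contributes $1$
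and a bridge contributes $c_e$, while $\vphi(c_e)\geq\max(0,\log c_e)$. We may
therefore suppose that $G$ is as in Section \ref{subsec11}.

Take the weights \eqref{equ4}. Let $a_e=\rho_{\eps_0}+\rho_{\eps_2}$ be the probability
that $e$ belongs to the tree. Proposition \ref{prop5} reads
\begin{equation}\label{equ13}
\log Z(G,c)=\sum_e\big(\vphi(c_e)-D_e\big),\qquad
D_e=\vphi(c_e)-a_e\log c_e-S(\sigma_e).
\end{equation}
The function $\sigma_e$ equals $\pm1$ on a set of measure $a_e$, and $\pm i$ on a set
of measure $1-a_e$. By Proposition \ref{prop7} and \eqref{equ12},
\begin{equation}\label{equ14}
S(\sigma_e)\leq\vphi(c)-a_e\log c\qquad\text{for every }c>0 .
\end{equation}
Choosing $c=c_e$ gives $D_e\geq0$. By \eqref{equ2}, this proves \eqref{equ3}.
\hspace*{\fill}$\square$

\bigskip\noindent{\bf Proof of Theorem \ref{thm1}.}
From now on all edges have weight $c=1/\sqrt3$, so that $h=3\vphi(c)-\log c$. We may
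assume that $G$ is connected. Write $m=3n-6-\ell$, with $\ell\geq0$. Theorem
\ref{thm2} gives
\begin{equation}\label{equ15}
\log\tau(G)\leq m\vphi(c)-(n-1)\log c\leq(n-1)h-\ell\vphi(c).
\end{equation}
On the other hand, consider connected subgraphs of the triangular lattice with $n$
vertices, all but $o(n)$ of which have degree six. They have $e^{hn+o(n)}$ spanning
trees. Indeed, the growth rate depends only on the local limit
\cite[Theorem 3.2]{Lyons}, and its value is given in \cite{Wu,Kenyon}. This proves
that $C=e^h$.

It remains to obtain the term $\kappa\df(G)$. Suppose first that $G$ is a
triangulation, and choose $r$ of degree at most $5$. By \eqref{equ13},
\begin{equation}\label{equ16}
\log\tau(G)\leq(n-1)h-\sum_eD_e .
\end{equation}
We bound $D_e$ from below in two ways. Since $s$ is concave, minimizing over the
parameter in \eqref{equ14} gives $S(\sigma_e)\leq s(a_e)$. As $s''\leq-\pi$,
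\begin{equation}\label{equ17}
D_e\geq\frac\pi2\Big(a_e-\frac13\Big)^2 .
\end{equation}

Next, let $f$ be the real part of $\sigma_e$, and suppose that
$\mu=\int f=\rho_{\eps_0}-\rho_{\eps_2}$ is nonzero. Fix a constant $A\geq1$ such that
$V(0)-V(i\delta)\leq A\delta^2$ for $|\delta|\leq1/2$. For such a $\delta$, and for
$d\geq2$, apply Proposition \ref{prop7} to $\sigma_e+i\delta\II_{[d,2d]}$. This gives
\[
D_e\geq\frac\delta2\int_0^1f(u)\log\frac{2d-u}{d-u}\,du-Ad\delta^2 .
\]
The logarithm differs from $\log2$ by at most $1/d$. Take $d=6/|\mu|$, so that the
integral has the sign of $\mu$ and modulus at least $|\mu|/2$. With
$\delta=\mu|\mu|/(48A)$, we obtain
\begin{equation}\label{equ18}
D_e\geq\kappa_0|\mu|^3,\qquad\kappa_0=\frac{1}{384A}.
\end{equation}
The numbers $\rho_{\eps_0}$ and $\rho_{\eps_2}$ are $(a_e\pm\mu)/2$. Hence
\eqref{equ17} and \eqref{equ18} imply that $D_e\geq\kappa_0|\rho_\eps-\frac16|^3$, both
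for $\eps=\eps_0$ and for $\eps=\eps_2$.

At a vertex $v\neq r$ of $G$ of degree $k$, the probabilities $\rho_\eps$ sum to $1$. By
convexity, and since $|k-6|\geq k/7$ when $k\neq6$,
\[
\sum_{\eps\ni v}\Big|\rho_\eps-\frac16\Big|^3\geq\frac{|k-6|^3}{216\,k^2}
\geq\frac{|k-6|}{216\cdot49}.
\]
Summing over $v\neq r$ gives $\sum_eD_e\geq\kappa_1(\df(G)-4)$, where
$\kappa_1=\kappa_0/(2\cdot216\cdot49)$. As $4\kappa_1<h$, equation \eqref{equ16} shows
that $\log\tau(G)\leq hn-\kappa_1\df(G)$.

For a general $G$, add $\ell$ edges to obtain a triangulation $G'$. Then
$\tau(G)\leq\tau(G')$ and $\df(G)\leq\df(G')+2\ell$. Averaging the bound for $G'$ with
\eqref{equ15},
\[
\log\tau(G)\leq hn-\tfrac12\big(\kappa_1\df(G')+\ell\vphi(c)\big)\leq hn-\kappa\df(G),
\]
where $\kappa=\min(\kappa_1/2,\vphi(c)/4)$.
\hspace*{\fill}$\square$

\end{document}
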